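\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title[Ces\`aro means and the Blum--Hanson problem]{Ces\`aro means along subsequences and the Blum--Hanson problem in $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A35; 37A30, 37A40, 46E30, 60G52}
\keywords{Ces\`aro means; Blum--Hanson property; contractions on $L^p$; Birkhoff orthogonality; odometers; stable processes}

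\begin{abstract}
Let $1<p<\infty$, $p\neq 2$. We construct a surjective isometry $T$ of $L^p[0,1]$ whose powers tend to zero in the weak operator topology, and an increasing sequence $(n_j)$, such that the Ces\`aro means of $(T^{n_j}f)$ diverge in norm for every $f\neq0$. This solves the Blum--Hanson problem for $L^p$ in the negative. We also find the exact size of the failure. For every contraction of $L^p$ and every $f$ with a weakly null orbit, the upper limit of the norms of these means is at most $\kappa_p\|f\|$, where $\kappa_p<1$ is an explicit constant, and our isometry gives equality at every $f$. Finally, we show that the Blum--Hanson theorem fails for individual functions in $L^p$ under an ergodic probability preserving transformation when $1\le p<2$, and under an infinite measure preserving transformation when $p>2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a real or complex Banach space, $T\in\mathcal B(X)$ a contraction, and $\nn=(n_j)_{j\ge0}$ a strictly increasing sequence in $\N_0$. For $\alpha>0$, the Ces\`aro means of order $\alpha$ of $T$ along $\nn$ are
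\[
M_N^\alpha(T,\nn)x=\frac1{k^{\alpha+1}(N)}\sum_{j=0}^Nk^\alpha(N-j)T^{n_j}x,\qquad k^\alpha(n)=\frac{\Gamma(n+\alpha)}{\Gamma(\alpha)\Gamma(n+1)}.
\]
When $n_j=j$, these are the normalized Ces\`aro sums which Abadias, Lizama, Miana and Velasco \cite{ALMV} describe as values of algebra homomorphisms. For a contraction the relevant homomorphism is
\[
\theta:\ell^1\to\mathcal B(X),\qquad \theta(a)=\sum_{n=0}^\infty a(n)T^n,
\]
and for any $\nn$ we have $M_N^\alpha(T,\nn)=\theta(a_N)$ with $\|a_N\|_1=1$ and $\|a_N\|_\infty\to0$. Means of this kind preserve weak convergence. A basic question of operator ergodic theory is whether they improve it to norm convergence.

Blum and Hanson \cite{BH} proved that they do for the operator $f\mapsto f\circ\tau$ induced by a mixing transformation $\tau$. Accordingly, $X$ is said to have the \emph{Blum--Hanson property} if, for every contraction $T$ and every $x\in X$,
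\begin{equation}\label{BH}
T^nx\to0\ \text{ weakly}\quad\Longrightarrow\quad \|M^1_N(T,\nn)x\|\to0\ \text{ for every }\nn.
\end{equation}
(A nonzero weak limit is a fixed vector and may be subtracted.) The \emph{conditional} Blum--Hanson property requires \eqref{BH} only for contractions whose powers converge in the weak operator topology.

Hilbert spaces have the Blum--Hanson property \cite{AS1,JK}, and $L^1$ has the conditional one \cite{AS1}. In 1975 Akcoglu and Sucheston \cite{AS2} proved the conditional statement for \emph{positive} contractions of $L^p$, $1<p<\infty$; see also Bellow \cite{Be}. M\"uller and Tomilov \cite{MT} proved \eqref{BH} for all contractions of $\ell^p$. Lef\`evre, Matheron and Primot \cite{LMP} found geometric criteria which cover many other spaces, but not $L^p[0,1]$. In the opposite direction, \eqref{BH} may fail in spaces of continuous functions \cite{AHR,LM} and for power bounded operators on Hilbert space \cite{MT}. The following question was left by the work of Akcoglu and Sucheston. It is recorded in \cite{MT,LMP} and in the survey \cite{Gr}, and to our knowledge it has remained open.

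\medskip
\noindent$(Q)$ \emph{Does $L^p[0,1]$, $1<p<\infty$, $p\ne2$, have the Blum--Hanson property, or at least the conditional one?}
\medskip

Our first aim is to answer both parts of $(Q)$ in the negative. For $1<p<\infty$ we prove that the following statements are equivalent:
\begin{itemize}
\item[(i)] $L^p[0,1]$ has the Blum--Hanson property.
\item[(ii)] Every surjective isometry of $L^p[0,1]$ whose powers tend to $0$ in the weak operator topology satisfies \eqref{BH} at some $x\neq0$.
\item[(iii)] $p=2$.
\end{itemize}

Our second aim is to find the correct substitute for the Blum--Hanson theorem in $L^p$. Put
\begin{equation}\label{kappa}
\kappa_p:=\sup_{t>0}\frac{|t^{p-1}-t|}{(t^{p-1}+t^p)^{1/p}\,(1+t^{p-1})^{1-1/p}},\qquad 1\le p<\infty .
\end{equation}
For instance, $\kappa_1=1$, $\kappa_2=0$ and $\kappa_4=(4/27)^{1/4}$. If $1<p<\infty$, $T$ is any contraction of $L^p$ and $T^nf\to0$ weakly, we show that
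\begin{equation}\label{sharp}
\limsup_{N\to\infty}\|M_N^\alpha(T,\nn)f\|_p\le\kappa_p\|f\|_p
\end{equation}
for all $\alpha>0$ and all $\nn$. For a suitable isometry $T$ and a suitable $\nn$, all orbits are weakly null and \eqref{sharp} is an equality for every $f$ and every $\alpha$. The ratio $n_j/j$ may grow as slowly as we wish.

Lastly, we return to the setting of Blum and Hanson. For $1\le p<\infty$ we prove:
\begin{itemize}
\item[(a)] The implication \eqref{BH} holds in $L^p$ for all probability preserving transformations if and only if $p\ge2$.
\item[(b)] It holds in $L^p$ for all measure preserving transformations of $\sigma$-finite spaces if and only if $p=2$.
\end{itemize}
In particular $L^1[0,1]$ fails the Blum--Hanson property, although it has the conditional one.

The counterexample to $(Q)$ rests on a real random variable $\eta$ with $\E\,\eta|\eta|^{p-2}=0$ and $\E\eta\ne0$. Such functions go back to Opial's proof that the duality map of $L^p$ is not weakly continuous \cite{Op}. We build an isometry whose matrix coefficients are governed by the first expectation and whose means are governed by the second.

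The paper has four further sections. Section 2 proves \eqref{sharp}, as a case of a theorem on uniformly smooth spaces (Theorem \ref{upper}). Section 3 contains the construction and the answer to $(Q)$ (Theorem \ref{main}). Statements (a) and (b) are proved in Section 4, using stable processes for $p<2$ and the failure of spectral synthesis on spheres for $p>2$. Section 5 treats Abel means, general Lebesgue spaces and positive operators.

\bigskip
\noindent{\bf Notation.} We write $\langle x,x^*\rangle=x^*(x)$, $1/p+1/p'=1$, and $\E$ for expectation. A sequence $(a_i)$ in $\ell^1=\ell^1(\N_0)$ is called \emph{spreading} if $\|a_i\|_1\le1$ and $\|a_i\|_\infty\to0$. The kernel $k^\alpha$ is positive and monotone, and
\begin{equation}\label{kernel}
\sum_{j=0}^Nk^\alpha(j)=k^{\alpha+1}(N),\qquad k^\alpha(N)\sim\frac{N^{\alpha-1}}{\Gamma(\alpha)},
\end{equation}
see \cite[Section 2]{ALMV}. Hence the weights of $M_N^\alpha(T,\nn)$ form a spreading sequence.

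\section{Birkhoff orthogonality and algebra homomorphisms}

This section contains the positive results. We bound $\theta$ along spreading sequences by a constant which measures the asymmetry of orthogonality in $X$.

Let $X$ be uniformly smooth. For $x\neq0$, let $Jx$ be the unique norm one functional with $\langle x,Jx\rangle=\|x\|$. Since $X^*$ is uniformly convex, for each $\varepsilon>0$ there is $\delta>0$ such that
\begin{equation}\label{smooth}
\|x^*\|\le1,\quad \Re\langle x,x^*\rangle>(1-\delta)\|x\|\quad\Longrightarrow\quad\|x^*-Jx\|<\varepsilon .
\end{equation}
Indeed, the hypothesis gives $\|x^*+Jx\|>2-\delta$. The relation $\langle u,Jy\rangle=0$ means that $y$ is orthogonal to $u$ in the sense of Birkhoff, that is, $\|y+\lambda u\|\ge\|y\|$ for all scalars $\lambda$.

\begin{definition}
The \emph{asymmetry} of a uniformly smooth space $X$ is
\[
\kappa(X):=\sup\{|\langle y,Ju\rangle| : \|y\|=\|u\|=1,\ \langle u,Jy\rangle=0\},
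\]
with $\kappa(X)=0$ if $\dim X=1$.
\end{definition}

Hilbert spaces have asymmetry $0$. In general $\kappa(X)<1$: if $\langle u,Jy\rangle=0$, then $\|\lambda Ju-Jy\|\ge1$ whenever $|\lambda|=1$, and we apply \eqref{smooth} with $\varepsilon=1$.

For $p>1$ the quotient in \eqref{kappa} is invariant under $t\mapsto1/t$ and tends to $0$ as $t\to0$. So the supremum is attained. It is positive exactly when $p\ne2$, and it is less than $1$ by H\"older's inequality. By homogeneity,
\begin{equation}\label{twopoint}
|st^{p-1}-ts^{p-1}|\le\kappa_p\,(s^pt^{p-1}+t^ps^{p-1})^{1/p}(s^{p-1}+t^{p-1})^{1/p'},\qquad s,t>0.
\end{equation}

\begin{proposition}\label{constant}
Let $1<p<\infty$.
\begin{itemize}
\item[(i)] There is a real random variable $\eta$, taking two nonzero values, with
\[
\E|\eta|^p=1,\qquad \E\,\eta|\eta|^{p-2}=0,\qquad \E\eta=\kappa_p.
\]
If $p\neq2$, then $|\eta|$ is not constant.
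\item[(ii)] Every real or complex $L^p$-space $X$ satisfies $\kappa(X)\le\kappa_p$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $t$ attain the supremum in \eqref{kappa}; note that $t\ne1$ if $p\ne2$. Let $\xi$ take the values $1$ and $-t$ with probabilities $t^{p-1}/(1+t^{p-1})$ and $1/(1+t^{p-1})$. Then $\E\,\xi|\xi|^{p-2}=0$ and $|\E\xi|=\kappa_p\|\xi\|_p$. Take $\eta=\pm\xi/\|\xi\|_p$.

(ii) Let $y,u$ be unit vectors of $L^p(\mu)$ with $\langle u,Jy\rangle=0$. Here $Jy=\bar y|y|^{p-2}$. After multiplying $y$ by a unimodular scalar, we may assume that $\langle y,Ju\rangle\ge0$. Regard $\xi=y/u$ as a random variable for the probability $|u|^p\,d\mu$. Then
\begin{equation}\label{xi}
\E\xi=\langle y,Ju\rangle,\qquad \E\,\xi|\xi|^{p-2}=0,\qquad \E|\xi|^p\le1.
\end{equation}
We may suppose that $\xi$ is real. Indeed, replace it by a variable which, conditionally on $\xi$, equals $\pm|\xi|$ with probabilities $\frac12(1\pm\Re\xi/|\xi|)$; this preserves \eqref{xi}.

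Let $\nu_+$ and $\nu_-$ be the restrictions to $(0,\infty)$ of the laws of $\xi$ and $-\xi$. By \eqref{xi}, $\int s^{p-1}d\nu_+(s)=\int t^{p-1}d\nu_-(t)=:c$, and we may assume that $c>0$. For each of the functions $\phi(x)=x$, $|x|^p$ and $1$ we have
\[
\E\big(\phi(\xi)1_{\{\xi\ne0\}}\big)=\frac1c\iint\big(t^{p-1}\phi(s)+s^{p-1}\phi(-t)\big)\,d\nu_+(s)\,d\nu_-(t).
\]
Integrating \eqref{twopoint} and using H\"older's inequality, we obtain
\[
|\E\xi|\le\kappa_p(\E|\xi|^p)^{1/p}\,\mathbb P(\xi\ne0)^{1/p'}\le\kappa_p. \qedhere
\]
\end{proof}

The idea of the next lemma is already present in the work on positive contractions \cite{AS2,Be}. We include the short proof.

\begin{lemma}\label{orbit}
Let $T$ be a contraction on a uniformly smooth space. Suppose that $z_n:=T^nx\to0$ weakly and $\|z_n\|\to1$. Then
\[
\gamma(d):=\sup_{n\ge0}|\langle z_{n+d},Jz_n\rangle|\longrightarrow0\qquad(d\to\infty).
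\]
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, take $\delta$ from \eqref{smooth} and $m$ with $(1-\delta)\|z_m\|<1$. For $n\ge m$, the functional $x^*=(T^*)^{n-m}Jz_n$ has norm at most $1$, and $\langle z_m,x^*\rangle=\|z_n\|\ge1$. Hence $\|x^*-Jz_m\|<\varepsilon$, and
\[
|\langle z_{n+d},Jz_n\rangle|=|\langle z_{m+d},x^*\rangle|\le|\langle z_{m+d},Jz_m\rangle|+\varepsilon\|x\|.
\]
Thus $\gamma(d)\le\max_{n\le m}|\langle z_{n+d},Jz_n\rangle|+\varepsilon\|x\|$, and the maximum tends to $0$ as $d\to\infty$.
\end{proof}

\begin{theorem}\label{upper}
Let $T$ be a contraction on a uniformly smooth space $X$, and suppose that $T^nx\to0$ weakly. Then, for every spreading sequence $(a_i)$,
\[
\limsup_{i\to\infty}\|\theta(a_i)x\|\le\kappa(X)\lim_{n\to\infty}\|T^nx\|.
\]
In particular, \eqref{sharp} holds for every contraction of an $L^p$-space, $1<p<\infty$.
\end{theorem}

\begin{proof}
Write $z_n=T^nx$. The case $\|z_n\|\to0$ is trivial, so we normalize $\|z_n\|\to1$. Put
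\[
\beta:=\lim_{\delta\to0^+}\sup\{\|\theta(a)x\| : \|a\|_1\le1,\ \|a\|_\infty\le\delta\}.
\]
Every spreading sequence satisfies $\limsup_i\|\theta(a_i)x\|\le\beta$, so we must show that $\beta\le\kappa(X)$. Assume that $\beta>0$, and choose a spreading sequence with $\|\theta(a_i)x\|\to\beta$. After deleting terms of total mass $o(1)$, we may suppose that each $a_i$ has finite support and that $\min\operatorname{supp}a_i\to\infty$.

Cutting $a_i$ at a median of $|a_i|$, we write $a_i=\frac12(b_i+c_i)$, where
\[
\|b_i\|_1=\|c_i\|_1=\|a_i\|_1,\qquad |b_i|,|c_i|\le2|a_i|,\qquad \max\operatorname{supp}b_i\le\min\operatorname{supp}c_i.
\]
Put $u_i=\theta(b_i)x$, $v_i=\theta(c_i)x$ and $x_i^*=J(u_i+v_i)$. Both $(b_i)$ and $(c_i)$ are spreading, so the upper limits of $\|u_i\|$ and $\|v_i\|$ are at most $\beta$. On the other hand, $\langle u_i+v_i,x_i^*\rangle\to2\beta$. It follows that
\begin{equation}\label{halves}
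\Re\langle u_i,x_i^*\rangle\to\beta,\qquad \Re\langle v_i,x_i^*\rangle\to\beta,\qquad \|v_i\|\to\beta.
\end{equation}
By the first limit, there is $m_i\in\operatorname{supp}b_i$ such that $y_i:=z_{m_i}$ satisfies $|\langle y_i,x_i^*\rangle|\ge\beta-o(1)$. Note that $\|y_i\|\to1$. Since $c_i$ is supported in $[m_i,\infty)$, Lemma \ref{orbit} gives
\[
|\langle v_i,Jy_i\rangle|\le\sum_{d\ge0}|c_i(m_i+d)|\,\gamma(d)\longrightarrow0.
\]
Set $w_i=v_i-\langle v_i,Jy_i\rangle\,y_i/\|y_i\|$. Then $\langle w_i,Jy_i\rangle=0$ and $\|w_i-v_i\|\to0$. From \eqref{halves} and \eqref{smooth} we get $\|x_i^*-Jw_i\|\to0$. Therefore
\[
\kappa(X)\|y_i\|\ge|\langle y_i,Jw_i\rangle|\ge\beta-o(1),
\]
and $\beta\le\kappa(X)$. The last assertion follows from Proposition \ref{constant} (ii).
\end{proof}

\section{Weighted odometers and Ces\`aro means}

We now construct the extremal isometry (Theorem \ref{main}). We allow operator valued weights, because they cost no extra work and are needed in Section 4. Weighted composition operators over nonsingular odometers are classical, see \cite{HMP}. The random choice of the weights is inspired by Ornstein's random spacers \cite{Or}.

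Throughout this section $1<p<\infty$, and $Z$ is an $L^p$-space over a $\sigma$-finite measure. The main case is that of the scalar field.

\begin{definition}
A \emph{weight system} on $Z$ consists of a compact metric space $K$ with a Borel probability $\nu$, a continuous function $s:K\to(0,\infty)$ with $\int s^p\,d\nu=1$, and a strongly continuous family $(g(v))_{v\in K}$ of commuting surjective isometries of $Z$. We associate with it the operators
\[
Pz=\int_Ks(v)g(v)z\,d\nu(v),\qquad Qz=\int_Ks(v)^{p-1}g(v)^{-1}z\,d\nu(v).
\]
\end{definition}

Fix a weight system and a vector $z\in Z$ with $QPz=0$. The function
\[
\psi(v,v'):=s(v)^{p-1}s(v')\,g(v)^{-1}g(v')z
\]
is continuous on $K\times K$, and its integral with respect to $\nu\otimes\nu$ is $QPz=0$.

\begin{lemma}\label{random}
There is a sequence $(v_j)_{j\ge0}$ in $K$ such that, as $r\to\infty$,
\begin{itemize}
\item[(i)] $\frac1r\sum_{j<r}\phi(v_j)\to\int\phi\,d\nu$ for every continuous map $\phi$ from $K$ to a Banach space;
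\item[(ii)] $\displaystyle\max_{0<|l|<r}\Big\|\frac1r\sum_{j:\ 0\le j,\,j+l<r}\psi(v_j,v_{j+l})\Big\|\to0.$
\end{itemize}
\end{lemma}

\begin{proof}
Choose the $v_j$ independently with law $\nu$. We claim that both properties hold almost surely. For (i), this is the strong law of large numbers, together with the separability of $C(K)$ and approximation by partitions of unity.

Partitions of unity also show that $\psi$ is a uniform limit of finite sums $\sum_i\psi_iz_i$, where $z_i\in Z$ and the $\psi_i$ are real continuous functions with integral zero. So it suffices to prove (ii) for a real function $\psi$ with $|\psi|\le1$ and integral zero. Fix $l\ne0$, and divide the indices $j$ into two classes according to the parity of $\lfloor j/|l|\rfloor$. Within each class the pairs $\{j,j+l\}$ are disjoint, so the variables $\psi(v_j,v_{j+l})$ are independent and centered. By Hoeffding's inequality \cite{Ho}, the maximum in (ii) exceeds $2\delta$ with probability at most $8re^{-\delta^2r/2}$. The Borel--Cantelli lemma finishes the proof.
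\end{proof}

Fix such a sequence, and write $s_j=s(v_j)$ and $A_j=s_jg(v_j)$.

Next we choose the sequence $\nn$. Let $w:\N\to[1,\infty)$ be any nondecreasing function with $w(j)\to\infty$. Put $h_1=1$. Given $h_m$, choose $t_m\in\N$ with $w(t_m)\ge h_m$, and set
\[
L_m=t_mh_m,\qquad N_m=2mL_m,\qquad r_m=2mN_m,\qquad h_{m+1}=r_mh_m.
\]
The intervals $(L_m,N_mh_m]$ are disjoint. From each of them delete the integers which are not multiples of $h_m$, and let $\nn=(n_j)_{j\ge0}$ enumerate what remains of $\N_0$. This sequence depends only on $w$, and it is the one used in all the examples below. Define $j_m$ by $n_{j_m}=N_mh_m$.

\begin{lemma}\label{sequence}
We have $n_j\le j\,w(j)$ for all $j\ge1$. Moreover $j_m\ge N_m$, and
\[
n_j\in\{lh_m:0\le l\le N_m\}\qquad\text{for } L_m<j\le j_m.
\]
\end{lemma}

\begin{proof}
If $n_j\le L_1$, then $n_j=j$. Suppose that $L_m<n_j\le L_{m+1}$. No multiple of $h_m$ in $[0,L_{m+1}]$ has been deleted, so $j\ge n_j/h_m>t_m$. Hence $n_j\le jh_m\le j\,w(j)$. The same inequality gives $j_m\ge N_m$. Finally, if $L_m<j\le j_m$, then $n_j\in(L_m,N_mh_m]$, and so $h_m$ divides $n_j$.
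\end{proof}

Let $\Omega=\prod_{m\ge1}\{0,\dots,r_m-1\}$. We identify $\omega\in\Omega$ with the formal sum $\sum_m\omega_mh_m$. Addition with carry makes $\Omega$ a compact group which contains $\Z$. We give it the product measure
\[
\mu=\bigotimes_{m\ge1}\mu_m,\qquad \mu_m(j)=\frac{s_j^p}{\sigma_m},\qquad \sigma_m=\sum_{j<r_m}s_j^p .
\]
By Lemma \ref{random} (i), $\sigma_m/r_m\to1$. Thus $\mu$ has no atoms, and $\mu(\Z)=0$. For $\omega\notin\Z$ and $n\in\Z$, the points $\omega$ and $\omega+n$ differ in finitely many digits. For any two points which differ in finitely many digits, put
\[
C(\omega,\omega')=\prod_{m\ge1}A_{\omega_m}^{-1}A_{\omega'_m}.
\]
All the factors commute, so $C(\omega,\omega')C(\omega',\omega'')=C(\omega,\omega'')$. We define an operator on $L^p(\mu;Z)$ by
\begin{equation}\label{defT}
Tf(\omega)=C(\omega,\omega+1)f(\omega+1).
\end{equation}
Its powers are $T^nf(\omega)=C(\omega,\omega+n)f(\omega+n)$.

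\begin{theorem}\label{construction}
The operator $T$ is a surjective isometry of $L^p(\mu;Z)$. For every scalar function $\varphi\in L^p(\mu)$, the vector $f=\varphi z$ has the following properties.
\begin{itemize}
\item[(i)] $T^nf\to0$ weakly.
\item[(ii)] If $d_m$ is the distance from $0$ to the convex hull of $\{T^{lh_m}f:0\le l\le N_m\}$, then $\liminf_md_m\ge\|\varphi\|_p\|Pz\|$.
\item[(iii)] $\limsup_N\|M_N^\alpha(T,\nn)f\|\ge\|\varphi\|_p\|Pz\|$ for every $\alpha>0$.
\end{itemize}
\end{theorem}

\begin{proof}
Up to a null set, $\Omega$ is a countable disjoint union of cylinders on each of which $\omega\mapsto\omega+1$ replaces one initial string of digits by another. On such a cylinder $C(\omega,\omega+1)$ is a fixed multiple of an isometry, and the map $\omega\mapsto\omega+1$ multiplies $\mu$ by the constant
\[
\prod_m s^p_{(\omega+1)_m}\big/s^p_{\omega_m}=\|C(\omega,\omega+1)\|^p .
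\]
Hence $T$ is an isometry. Its inverse is obtained by replacing $+1$ with $-1$ in \eqref{defT}. In proving (i) and (ii) we may assume, by density, that $\varphi$ depends on finitely many digits.

(i) Define
\[
G_m(l)=\int_\Omega C(\omega,\omega+lh_m)\,d\mu(\omega),\qquad R_m(l)=\sum_{j:\ 0\le j,\,j+l<r_m}\mu_m(j)A_j^{-1}A_{j+l}.
\]
The integrand in $G_m(l)$ is countably valued and depends only on the digits of index at least $m$. Since $\int\|C(\omega,\omega+n)\|^p\,d\mu=1$, we have $\|G_m(l)\|\le1$. Also $R_m(l)z=\sigma_m^{-1}\sum_j\psi(v_j,v_{j+l})$, so Lemma \ref{random} (ii) gives
\[
\varepsilon_m:=\max_{0<|l|<r_m}\|R_m(l)z\|\longrightarrow0.
\]
Let $1\le l<r_m$ and $\omega_m=j$. If $j+l<r_m$, adding $lh_m$ to $\omega$ changes only the $m$-th digit. Otherwise that digit becomes $j+l-r_m$ and $1$ is carried. By the independence of the digits,
\[
G_m(l)=R_m(l)+G_{m+1}(1)R_m(l-r_m).
\]
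Thus $\|G_m(l)z\|\le2\varepsilon_m$. Since $G_m(r_m)=G_{m+1}(1)$, we obtain
\begin{equation}\label{decay}
\|G_m(l)z\|\le2\max(\varepsilon_m,\varepsilon_{m+1}),\qquad 1\le l\le r_m.
\end{equation}

Let $F\in L^{p'}(\mu;Z^*)$ depend on finitely many digits. Such functions are dense in the dual of $L^p(\mu;Z)$. Let $h_m\le n<h_{m+1}$, with $m$ so large that $\varphi$ and $F$ depend only on the first $m-1$ digits. These digits form an integer $\xi\in[0,h_m)$, and we denote the corresponding cylinder by $[\xi]$. Write
\[
\xi+n=\xi'+l(\xi)h_m,\qquad 0\le\xi'<h_m .
\]
Then $\xi\mapsto\xi'$ is a permutation, and $1\le l(\xi)\le r_m$. For $\omega\in[\xi]$ we have $C(\omega,\omega+n)=C(\xi,\xi')\,C(\omega,\omega+l(\xi)h_m)$. Integrating first in the digits of index at least $m$, we get
\[
\langle T^nf,F\rangle=\sum_{\xi<h_m}\mu[\xi]\,\varphi(\xi')\,\big\langle C(\xi,\xi')G_m(l(\xi))z,F(\xi)\big\rangle .
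\]
Now $\|C(\xi,\xi')\|=(\mu[\xi']/\mu[\xi])^{1/p}$. Hence \eqref{decay} and H\"older's inequality yield
\[
|\langle T^nf,F\rangle|\le2\max(\varepsilon_m,\varepsilon_{m+1})\,\|\varphi\|_p\|F\|_{p'},
\]
which tends to $0$ as $n\to\infty$.

(ii) Let $\varphi$ depend only on the first $m-1$ digits, and let $c_0,\dots,c_{N_m}\ge0$ have sum $1$. If $\omega_m=j<r_m-N_m$ and $0\le l\le N_m$, no carry occurs and
\[
T^{lh_m}f(\omega)=\varphi(\omega)A_j^{-1}A_{j+l}z .
\]
Moreover $\mu_m(j)\|A_j^{-1}y\|^p=\|y\|^p/\sigma_m$ for $y\in Z$. By Jensen's inequality,
\begin{align*}
\Big\|\sum_lc_lT^{lh_m}f\Big\|^p&\ge\frac{\|\varphi\|_p^p}{\sigma_m}\sum_{j<r_m-N_m}\Big\|\sum_lc_lA_{j+l}z\Big\|^p\\
&\ge\|\varphi\|_p^p\,\frac{r_m-N_m}{\sigma_m}\,\Big\|\sum_lc_l\,\frac1{r_m-N_m}\sum_{j<r_m-N_m}A_{j+l}z\Big\|^p .
\end{align*}
The inner average over $j$ differs from $r_m^{-1}\sum_{j<r_m}A_jz$ by $O(N_m/r_m)$, uniformly in $l$. By Lemma \ref{random} (i), it therefore tends to $Pz$ uniformly in $l$. As $(r_m-N_m)/\sigma_m\to1$, this proves (ii).

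(iii) Take $N=j_m$. By \eqref{kernel}, the indices $j\le L_m$ have total weight
\[
1-\frac{k^{\alpha+1}(j_m-L_m-1)}{k^{\alpha+1}(j_m)}
\]
in $M_N^\alpha(T,\nn)$. This tends to $0$, because $L_m/j_m\le1/(2m)$. By Lemma \ref{sequence}, all the other terms involve powers $T^{lh_m}$ with $0\le l\le N_m$. Now apply (ii).
\end{proof}

We can now answer $(Q)$.

\begin{theorem}\label{main}
Let $w:\N\to[1,\infty)$ be nondecreasing and unbounded. There is a strictly increasing sequence $\nn$, with $n_j\le j\,w(j)$ for $j\ge1$, which has the following property. For every $1<p<\infty$ there is a surjective isometry $T$ of the real or complex space $L^p[0,1]$ such that
\begin{itemize}
\item[(i)] $T^n\to0$ in the weak operator topology;
\item[(ii)] $\displaystyle\limsup_{N\to\infty}\|M_N^\alpha(T,\nn)f\|_p=\kappa_p\|f\|_p$ for all $f\in L^p[0,1]$ and all $\alpha>0$.
\end{itemize}
If $p\ne2$, these means diverge in norm for every $f\ne0$. In particular, $L^p[0,1]$ then fails the conditional Blum--Hanson property.
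\end{theorem}

\begin{proof}
Let $Z$ be the scalar field and $z=1$. Take $\eta$ from Proposition \ref{constant} (i), defined on a two point probability space $(K,\nu)$, and put $s=|\eta|$ and $g=\operatorname{sign}\eta$. Then
\[
Q=\E\,\eta|\eta|^{p-2}=0,\qquad P=\E\eta=\kappa_p .
\]
The space $(\Omega,\mu)$ is a standard probability space without atoms, so it is isomorphic to $[0,1]$. Theorem \ref{construction} gives (i) and the inequality $\ge$ in (ii). Theorem \ref{upper} gives the reverse inequality. By (i) the means tend weakly to $0$, so they cannot converge in norm when $\kappa_p\|f\|_p>0$.
\end{proof}

Since $\kappa_p=0$ only for $p=2$, Theorems \ref{upper} and \ref{main} prove the equivalence of the statements (i)--(iii) in the Introduction.

\section{Measure preserving transformations and spectral synthesis}

For a measure preserving transformation $\tau$, write $U_\tau f=f\circ\tau$. This operator is positive, so by \cite{AS1,AS2} it satisfies \eqref{BH} whenever all its orbits converge weakly. We show that the corresponding statement for a single orbit is false for each $p\ne2$.

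For $p<2$ we pass from isometries to stationary stable processes, as in \cite{Ha}. We use two known facts. Let $1<q<2$, and let $T$ be a surjective isometry of the real space $L^q(\mu)$.
\begin{itemize}
\item[(S1)] For $u\in L^q(\mu)$ there is a stationary symmetric $q$-stable process $(X_n)_{n\in\Z}$ such that
\[
\E\exp\Big(i\sum_n c_nX_n\Big)=\exp\Big(-\Big\|\sum_n c_nT^nu\Big\|_q^q\Big)
\]
for all finitely supported real sequences $(c_n)$. For $1\le p<q$ one has $\|\sum c_nX_n\|_p=C_{p,q}\|\sum c_nT^nu\|_q$ with $0<C_{p,q}<\infty$. See \cite[Chapters 1 and 3]{ST}.
\item[(S2)] Suppose that $Tu=\epsilon\,(d(\mu\circ S)/d\mu)^{1/q}\,u\circ S$, where $\epsilon$ takes values $\pm1$ and $S$ is an invertible nonsingular transformation with no invariant probability absolutely continuous with respect to $\mu$. Then the process in (S1) is ergodic \cite{Sa}.
\end{itemize}

\begin{theorem}\label{probability}
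Let $1\le p<q<2$. There are an ergodic invertible measure preserving transformation $\tau$ of $[0,1]$ and a nonzero $f\in L^p[0,1]$ such that $f\circ\tau^n\to0$ weakly in $L^p$, while
\[
\limsup_{N\to\infty}\|M_N^\alpha(U_\tau,\nn)f\|_p=\kappa_q\|f\|_p>0,\qquad\alpha>0.
\]
\end{theorem}

\begin{proof}
Let $T$ be the isometry of the real space $L^q(\Omega,\mu)$ built in the proof of Theorem \ref{main}. Apply (S1) with $u=1$. Let $\tau$ be the shift on $\R^\Z$, endowed with the law of $(X_n)$, and let $f=X_0$. This probability space is standard and has no atoms, so we identify it with $[0,1]$. The correspondence $T^n1\mapsto f\circ\tau^n$ extends to a constant multiple of an isometry from the closed span of $\{T^n1\}$ into $L^p$. Thus weak convergence and the value of the upper limit are inherited from Theorem \ref{main}.

It remains to check the hypothesis of (S2) for $S\omega=\omega+1$. The only $S$-invariant probability is Haar measure, which is the product of the uniform measures on the digits. By Lemma \ref{random} (i), the Hellinger affinities of the factors satisfy
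\[
\sum_{j<r_m}\Big(\frac{\mu_m(j)}{r_m}\Big)^{1/2}=\frac1{\sqrt{r_m\sigma_m}}\sum_{j<r_m}s_j^{q/2}\longrightarrow\E|\eta|^{q/2}.
\]
The limit is less than $1$, since $\E|\eta|^q=1$ and $|\eta|$ is not constant. By Kakutani's theorem \cite{Ka}, Haar measure is singular with respect to $\mu$.
\end{proof}

For $p>2$ the mechanism is different. With the weight $s=1$, the operators $P$ and $Q$ are formally adjoint to each other, so in $L^2$ the relation $QPz=0$ would force $Pz=0$. In $L^p(\R^d)$ this implication fails, because spheres are not sets of spectral synthesis. The function $z$ below is a version of Schwartz's example \cite{Sc}: its Fourier transform is a distribution of order one carried by a sphere.

\begin{theorem}\label{infinite}
Let $2<p<\infty$. There are an invertible measure preserving transformation $\tau$ of a $\sigma$-finite measure space and $f\in L^p$ such that $f\circ\tau^n\to0$ weakly in $L^p$, while
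\[
\limsup_{N\to\infty}\|M_N^\alpha(U_\tau,\nn)f\|_p>0,\qquad\alpha>0.
\]
\end{theorem}

\begin{proof}
Choose an integer $d>3p/(p-2)$ and put $Z=L^p(\R^d)$. Let $\nu$ be the uniform probability on the unit sphere $K$ of $\R^d$, let $s=1$, and let $g(v)u(x)=u(x+v)$. Then $P=Q$ is the spherical mean operator. For $\rho>0$ put
\[
u_\rho(x):=\int_Ke^{i\rho x\cdot v}\,d\nu(v)=\Lambda(\rho|x|),\qquad \Lambda(t)=\Gamma(d/2)\,(2/t)^{d/2-1}J_{d/2-1}(t),
\]
where $J_{d/2-1}$ is the Bessel function. The function $\Lambda$ has positive zeros, they are simple, and $\Lambda'(t)=O(t^{-(d-1)/2})$ as $t\to\infty$; see \cite{Wa}. Fix a positive zero $\rho_0$ and define
\[
z(x):=\frac{\partial u_\rho(x)}{\partial\rho}\Big|_{\rho=\rho_0}=|x|\,\Lambda'(\rho_0|x|).
\]
This function is continuous and is $O(|x|^{-(d-3)/2})$ at infinity. Since $p(d-3)/2>d$, it belongs to $L^p(\R^d)$.

By Fubini's theorem, $Pu_\rho=\Lambda(\rho)u_\rho$ pointwise. Differentiating at $\rho_0$, we obtain
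\[
Pz=\Lambda'(\rho_0)u_{\rho_0}\ne0,\qquad QPz=\Lambda'(\rho_0)\Lambda(\rho_0)u_{\rho_0}=0.
\]
So Theorem \ref{construction} applies to $f(\omega,x)=z(x)$. As $s=1$, the measure $\mu$ is Haar measure, and $T=U_\tau$ for the measure preserving transformation
\[
\tau(\omega,x)=\Big(\omega+1,\ x+\sum_m\big(v_{(\omega+1)_m}-v_{\omega_m}\big)\Big)
\]
of $\Omega\times\R^d$.
\end{proof}

\begin{corollary}
Let $1\le p<\infty$. The implication \eqref{BH} holds in $L^p$ for the operators $U_\tau$ of all probability preserving transformations if and only if $p\ge2$. It holds for those of all measure preserving transformations of $\sigma$-finite spaces if and only if $p=2$.
\end{corollary}

\begin{proof}
The negative assertions are Theorems \ref{probability} and \ref{infinite}, and the case $p=2$ is the Hilbert space theorem. Let $p>2$, let $\tau$ preserve a probability, and let $f\circ\tau^n\to0$ weakly in $L^p$. The same is then true in $L^2$, so the means tend to $0$ in $L^2$. By Jensen's inequality, the functions $|M_N^1(U_\tau,\nn)f|^p$ are dominated by averages of the identically distributed functions $|f|^p\circ\tau^n$. Hence they are uniformly integrable, and the means tend to $0$ in $L^p$.
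\end{proof}

\section{Applications, examples and final comments}

We close with some consequences of the main theorems, and with examples showing that earlier results cannot be improved.

\subsection{Abel means}
Replacing Ces\`aro summation by Abel summation does not restore convergence.

\begin{corollary}
For $T$ and $\nn$ as constructed in Theorem \ref{main}, and for every $f\in L^p[0,1]$,
\[
\limsup_{t\to1^-}\Big\|(1-t)\sum_{j=0}^\infty t^jT^{n_j}f\Big\|_p=\kappa_p\|f\|_p .
\]
\end{corollary}

\begin{proof}
The upper bound follows from Theorem \ref{upper}. For the lower bound take $1-t=(L_mN_m)^{-1/2}$. The indices $j\le L_m$ have total weight at most $(L_m+1)(1-t)$, and the indices $j>j_m$ have total weight at most $t^{N_m}\le e^{-\sqrt{2m}}$. Both quantities tend to $0$. Now use Lemma \ref{sequence} and Theorem \ref{construction} (ii).
\end{proof}

\subsection{The Blum--Hanson constant of a Lebesgue space}
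Let $\beta(X)$ be the least constant $C$ such that $\limsup_N\|M_N^1(T,\nn)x\|\le C\|x\|$ for all contractions $T$ on $X$, all $x$ with a weakly null orbit, and all strictly increasing sequences $\nn$. Thus $X$ has the Blum--Hanson property if and only if $\beta(X)=0$.

\begin{corollary}
Let $\lambda$ be a $\sigma$-finite measure and $1\le p<\infty$. Then
\[
\beta(L^p(\lambda))=\begin{cases}0&\text{if $\lambda$ is purely atomic,}\\ \kappa_p&\text{otherwise.}\end{cases}
\]
\end{corollary}

\begin{proof}
The atomic case is the theorem of M\"uller and Tomilov \cite{MT}, or the Schur property when $p=1$. In the other case there are an isometric embedding $V:L^p[0,1]\to L^p(\lambda)$ and a contraction $E$ with $EV=I$. Since $(VTE)^n=VT^nE$ for $n\ge1$, we have $\beta(L^p(\lambda))\ge\beta(L^p[0,1])$. For $p>1$ the result now follows from Theorems \ref{upper} and \ref{main}.

For $p=1$, Theorem \ref{probability} gives $\beta(L^1[0,1])\ge\kappa_q$ for all $1<q<2$. Letting $q\to1$ in \eqref{kappa} with $t$ fixed, we get $\beta(L^1[0,1])\ge|1-t|/(1+t)$ for every $t>0$. Hence $\beta(L^1(\lambda))=1=\kappa_1$.
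\end{proof}

\subsection{Examples}

\begin{example}
Positivity does not improve the constant in \eqref{sharp}. Let $Z$ be the two dimensional $\ell^p$-space, $z=(1,-1)$ and $s=|\eta|$. Let $g$ be the identity where $\eta>0$ and the exchange of the two coordinates where $\eta<0$. Then $Qz=0$ and $Pz=\kappa_pz$. Theorem \ref{construction} produces a \emph{positive} surjective isometry of an $L^p$-space such that every function $\varphi z$ has a weakly null orbit and gives equality in \eqref{sharp}. Thus the hypothesis in \cite{AS2} that all orbits converge weakly cannot be dropped.
\end{example}

\begin{example}
Let $X$ be a rearrangement invariant Banach function space on $[0,1]$ which contains $L^p$ for some $p<2$. Take $\tau$ and $f$ from Theorem \ref{probability}. Then $U_\tau$ is an isometry of $X$. Every real linear combination of the functions $f\circ\tau^n$ has the distribution of a multiple of $f$, so the norms of $X$ and $L^p$ are proportional on their span. Therefore $X$ fails the Blum--Hanson property. This applies to all the Orlicz and Lorentz spaces containing such an $L^p$, with any rearrangement invariant norm.
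\end{example}

\subsection{Final comments}
Jones and Lin \cite{JL} proved that if $T$ is power bounded and $T^nx\to0$ weakly, then $\|M^1_N(T,\nn)x\|\to0$ for every sequence with $n_j=O(j)$. Theorem \ref{main} shows that this growth condition cannot be relaxed at all, even for isometries of $L^p$. For positive results along regular sparse sequences in Hilbert space, see \cite{EM}.

One endpoint question is left open. The function in Theorem \ref{probability} does not belong to $L^q$, whereas for probability preserving transformations \eqref{BH} holds at every square integrable function. We do not know whether \eqref{BH} can fail, for such a transformation, at a function in $\bigcap_{p<2}L^p$.

\end{document}
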